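\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}

\begin{document}

\title[Bounded hypersurfaces of constant scalar curvature]{Complete bounded hypersurfaces of constant scalar curvature in space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C42, 35J60, 53C21}
\keywords{Calabi problem, scalar curvature, complete hypersurface, Hessian equation, gluing}

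\begin{abstract}
Let $n\geq5$. We prove that every ball in $\R^{n+1}$ contains a smooth complete immersed hypersurface of zero scalar curvature. Thus the scalar curvature analogue of Calabi's unboundedness conjecture is false. More generally, every ball in an $(n+1)$-dimensional space form contains a complete noncompact hypersurface of any prescribed constant scalar curvature. For $n=3,4$, the same holds when the constant exceeds the scalar curvature of a totally geodesic hypersurface. In particular, hyperbolic space contains complete bounded scalar-flat hypersurfaces of every dimension $n\geq3$. The main ingredients are a symmetry reduction, which turns the Gauss equation into a concave elliptic equation in three variables, and a gluing construction which replaces an excess of scalar curvature by a large number of small necks.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

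\section{Introduction}

A closed Euclidean hypersurface has a point of strict convexity, so neither its mean curvature nor its scalar curvature can vanish identically. It is a classical problem to decide how much of this remains true for hypersurfaces which are only complete and bounded. Calabi \cite{Cal} conjectured that complete minimal hypersurfaces are unbounded. Nadirashvili \cite{Nad} disproved this for surfaces by means of the Weierstrass representation. Recently, M{\o}ller \cite{Mol} constructed counterexamples in all dimensions from a $\bar\partial$-system on a two-dimensional orbit space.

For the scalar curvature, the known results go in the opposite direction. A complete flat surface in $\R^3$ is a cylinder \cite{HN} and is therefore unbounded. By Omori's maximum principle \cite{Omo}, a complete bounded Euclidean hypersurface whose sectional curvature is bounded below has a point of strict convexity, and so cannot be scalar-flat. Jorge and Koutroufiotis \cite{JK} and Al\'ias, Dajczer and Rigoli \cite{ADR} obtained curvature estimates for bounded hypersurfaces under weaker assumptions. Their results exclude bounded scalar-flat hypersurfaces only when the sectional curvature is controlled in some way. For positive constant scalar curvature, Cheng and Yau \cite{CY} classified the complete hypersurfaces with nonnegative sectional curvature, and Ros \cite{Ros} proved that closed embedded ones are spheres. To our knowledge, it was not known in any dimension $n\geq3$ whether a complete scalar-flat hypersurface can be bounded.

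The theorems of Nadirashvili and M{\o}ller are the nearest precedents for our result. Both use rapidly oscillating deformations of a surface. These have no direct counterpart here, because the second fundamental form of a scalar-flat Euclidean hypersurface never has rank two. We use infinitely many connected sums instead.

\subsection{Main result}

Let $\mathbb Q^{n+1}_K$ be the simply connected space form of sectional curvature $K$. For a hypersurface with Weingarten map $A$ and mean curvature $H=\tr A$, the Gauss equation reads
\begin{equation}\label{eq:gauss}
 \mathrm{Scal}=n(n-1)K+H^2-|A|^2.
\end{equation}

\begin{theorem}\label{thm:main}
Let $K,R\in\R$. Suppose that either $n\geq5$, or $n\in\{3,4\}$ and $R>n(n-1)K$. Then every open ball in $\mathbb Q^{n+1}_K$ contains a smooth connected complete noncompact immersed hypersurface of constant scalar curvature $R$. In particular, there are complete bounded scalar-flat hypersurfaces in $\R^{n+1}$ for every $n\geq5$, and in $\mathbb H^{n+1}$ for every $n\geq3$.
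\end{theorem}

The theorem also shows that, for every $n\geq3$, a complete bounded hypersurface of $\R^{n+1}$ with positive constant scalar curvature need not be a sphere. We do not treat $n\in\{3,4\}$ with $R\leq n(n-1)K$. In particular, the scalar-flat problem in $\R^4$ and $\R^5$ remains open.

\subsection{Outline of the proof}

First, we divide by a compact group of isometries with a four-dimensional orbit space. The Gauss equation then becomes
\begin{equation*}
 \tr B=\sqrt{|B|^2+\psi},\qquad B=A+aI,
\end{equation*}
for a three-dimensional hypersurface, where $a$ and $\psi$ depend on the position and the normal. The curvature of the orbits makes $\psi$ positive, even when $R\leq n(n-1)K$. The reduced equation is therefore concave and elliptic.

Second, we close up a compact solution with boundary by a cap on which the scalar curvature is too large. We remove the excess by solving a Hessian equation with poles on a net of mesh $\ell$ in the cap. Near each pole the solution looks like one end of a Schwarzschild hypersurface of size comparable to $\ell^3$.

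Third, we insert a neck at each pole and attach its other end to a new solution of diameter comparable to $\delta$. The new piece is itself a thin Schwarzschild hypersurface. Its Gauss map omits only two points, so its axis can be prescribed almost arbitrarily, whatever the direction of the neck. A linear estimate and a balancing argument produce an exact solution.

Finally, we take these axes nearly radial. One step then moves the boundary to an additional intrinsic distance of order $\delta$, and it increases the extrinsic radius by an arbitrarily small multiple of $\delta$. Iteration gives the theorem.

The last idea is due to Nadirashvili \cite{Nad}, and complete bounded surfaces modeled on a tree go back to Rozendorn \cite{Roz}. The replacement of positive scalar curvature by many Schwarzschild necks is familiar from the lattice universes of Lindquist and Wheeler \cite{LW}. Our treatment of the cokernel follows the method of Kapouleas \cite{Kap}.

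\subsection{Organization of the paper}

Section~\ref{sec:reduction} contains the reduction and the model hypersurfaces. Section~\ref{sec:poles} solves the Hessian equation with poles. Section~\ref{sec:approx} constructs the approximate solutions, Section~\ref{sec:linear} inverts the linearized operator, and Section~\ref{sec:exact} produces exact solutions. The iteration is carried out in Section~\ref{sec:final}.

\section{Reduction to a concave equation}\label{sec:reduction}

We use the convention $A=\bar\nabla\nu$, and we write $2\sigma_2(B)=(\tr B)^2-|B|^2$. The \emph{graph} of a function $v$ over a hypersurface is the immersion $x\mapsto\exp_x(-v(x)\nu(x))$. With this sign, its Weingarten map is $A+\nabla^2v$ to leading order. For a symmetric $3\times3$ matrix $B$ and $\psi\geq0$, set
\begin{equation*}
 G(B,\psi)=\tr B-\sqrt{|B|^2+\psi}.
\end{equation*}
When $\psi>0$, the equation $G(B,\psi)=0$ means that $\tr B>0$ and $2\sigma_2(B)=\psi$.

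\subsection{The Gauss equation for invariant hypersurfaces}

\begin{lemma}[Reduction]\label{lem:reduction}
Fix $n,K,R$ and a ball as in Theorem~\ref{thm:main}. There are a Riemannian four-manifold $X$ and smooth functions $a$ and $\psi>0$ on its unit tangent bundle with the following properties. Let $\Sigma$ be a two-sided immersed hypersurface in $X$ satisfying
\begin{equation}\label{eq:main}
 \GG[\Sigma]:=G\bigl(B,\psi(x,\nu)\bigr)=0,\qquad B=A+a(x,\nu)I.
\end{equation}
\begin{enumerate}
\item If $\Sigma$ is connected, complete and noncompact, then the ball contains a hypersurface as in Theorem~\ref{thm:main}.
\item The linearization $\LL$ of $\GG$ on graphs over $\Sigma$ is symmetric with respect to a smooth positive density.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a group $\Gamma$ of rotations about the center of the ball. Take $\Gamma$ trivial if $n=3$, and let $\Gamma=SO(2)$ rotate one coordinate plane if $n=4$. If $n\geq5$, let $\Gamma=U(1)\times SO(n-3)$ act on $\R^{n+1}=\mathbb C^2\oplus\R^{n-3}$, with $U(1)$ acting by scalars on $\mathbb C^2$. In each case the principal orbits are compact and connected and have codimension four. Let $X$ be a small neighborhood of one such orbit in the orbit space of the ball, with the quotient metric.

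Let $\widehat\Sigma$ be the invariant hypersurface over $\Sigma$. In the horizontal and vertical splitting, its Weingarten map is
\begin{equation*}
 \widehat A=\begin{pmatrix}A&A''\\(A'')^T&A'\end{pmatrix}.
\end{equation*}
For a Killing field $Y$ of the action, invariance of $\nu$ gives $\widehat AY=\bar\nabla_\nu Y$. Hence $h=\tr A'$ and $\theta=|A'|^2+2|A''|^2$ are smooth functions of $(x,\nu)$ alone. With $B=A+\frac h2I$, we compute
\begin{equation}\label{eq:reduced}
 2\sigma_2(\widehat A)=(H+h)^2-|A|^2-\theta=2\sigma_2(B)-\theta-\tfrac12h^2.
\end{equation}
Put $a=h/2$ and $\psi=R-n(n-1)K+\theta+h^2/2$. By \eqref{eq:gauss}, solutions of \eqref{eq:main} lift to hypersurfaces of scalar curvature $R$.

If $R>n(n-1)K$, then $\psi>0$. Suppose that $n\geq5$. In Euclidean space the fields $Y$ are linear, and $\theta=0$ would force $Y(\nu)=0$ for all of them. This is impossible because $\Gamma$ fixes no nonzero vector. By scaling, $\theta\geq ct^{-2}$ for all normals along the orbit through $\exp(tx_0)$, where $x_0$ is a fixed principal vector and $t$ is small. This holds for every $K$. Centering $X$ at such an orbit gives $\psi>0$.

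The projection $\widehat\Sigma\to\Sigma$ is a Riemannian submersion and a bundle with compact connected fibers. This proves (1). In a space form, the linearization of $\sigma_2(\widehat A)$ is $\operatorname{div}((\widehat HI-\widehat A)\nabla\,\cdot\,)$ plus a potential \cite{Rei}. By \eqref{eq:reduced}, its restriction to invariant functions is $(\tr B)\LL$. This proves (2).
\end{proof}

From now on a \emph{solution} is a smooth hypersurface of $X$ satisfying \eqref{eq:main}.

\subsection{Barriers and the Schwarzschild hypersurface}

The function $G$ is concave in $B$, and
\begin{equation}\label{eq:superadd}
 G(B+B',\psi)\geq G(B,\psi)+G(B',0),\qquad G(sB,s^2\psi)=sG(B,\psi)\quad(s>0).
\end{equation}
Since $G(B',0)\geq0$ for $B'\geq0$, it is nondecreasing in $B$. Its derivative
\begin{equation*}
 P=I-\frac{B}{\sqrt{|B|^2+\psi}}
\end{equation*}
is positive definite if $\psi>0$ or if $B$ has rank at least two. We will consider the Hessian equation
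\begin{equation}\label{eq:hessian}
 G(B+\nabla^2v,\psi)=0
\end{equation}
on a Riemannian three-manifold, where the tensor $B$ and the function $\psi$ are given. Subsolutions satisfy $G\geq0$, and supersolutions satisfy $G\leq0$. When $\psi>0$, the difference of two smooth solutions satisfies a linear elliptic equation without a zeroth order term, and the usual comparison principle holds.

Let $\rho$ be the distance from a point. Then
\begin{equation}\label{eq:E}
 \nabla^2\sqrt\rho=E+O(\sqrt\rho),\qquad \nabla^2\rho^2=2I+O(\rho^2),\qquad E=\tfrac14\rho^{-3/2}\operatorname{diag}(-1,2,2),
\end{equation}
where the errors are proportional to a curvature bound. The basic identity is $G(E,0)=0$. It implies that, for $\alpha\geq0$ and $b>\sup|B|$, the function
\begin{equation}\label{eq:barrier}
 \alpha\sqrt\rho-b\rho^2
\end{equation}
is a strict supersolution of \eqref{eq:hessian} wherever its Hessian is within $b$ of $\alpha E-2bI$. On $\R^3\setminus\{0\}$, the linearization of $G(D^2v,0)$ at $\sqrt\rho$ is
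\begin{equation}\label{eq:cone}
 \LL_0=\tfrac13\bigl(4\partial_\rho^2+2\rho^{-1}\partial_\rho+\rho^{-2}\Delta_{\Sph^2}\bigr).
\end{equation}
Its indicial roots are $-j/2$ and $(j+1)/2$ for $j=0,1,2,\dots$.

In $\R^4$, let $\rho$ be the distance from the $x_4$-axis. The Schwarzschild hypersurface with parameter $m>0$ is
\begin{equation*}
 S^m=\bigl\{x_4=\pm2\sqrt{m(\rho-m)}\bigr\},
\end{equation*}
with the normal $\nu_0$ pointing away from the axis. See \cite{HL}. Its principal curvatures are $\frac12\sqrt m\,\rho^{-3/2}(-1,2,2)$, so $H=|A|$. The Gauss map is a diffeomorphism onto $\Sph^3\setminus\{\pm e_4\}$, and the distance of $\nu_0$ from the poles is comparable to $\sqrt{m/\rho}$. The linearization of $\sigma_2$ is $\operatorname{div}((HI-A)\nabla\,\cdot\,)+3|\det A|$, and $HI-A=|\det A|A^{-2}$. In the Gauss parametrization, the linearization of $H-|A|$ is therefore
\begin{equation}\label{eq:jacobi}
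 \frac{|\det A|}{H}\bigl(\Delta_{\Sph^3}+3\bigr).
\end{equation}

We also need to change one end. For small $\xi\in\R^4$, choose linear similarities $T_\xi$, smooth in $\xi$, with $T_0=I$ and $T_\xi e_4=e_4+\xi$. Fix a smooth function $\vartheta$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $S^m_\xi$ be the immersion $x\mapsto T_{\vartheta(x_4)\xi}\,x$ of $S^m$.

\begin{lemma}[Flux formula]\label{lem:flux}
Let $\Sigma$ be the graph over $S^m_\xi$ of a smooth function $w$ with $|\nabla^kw|=O(\rho^{\gamma-k})$ for $k\leq2$, where $\gamma<1/2$. If $\sigma_2(A)$ has compact support on $\Sigma$, then
\begin{equation*}
 \int_\Sigma2\sigma_2(A)\,\nu=-8\pi m\,\xi.
\end{equation*}
\end{lemma}

\begin{proof}
For $e\in\R^4$, the two-form $\Omega_e=\det(e,\nu,d\nu,dx)$ satisfies $d\Omega_e=2\sigma_2(A)\langle e,\nu\rangle\,d\mathrm{vol}$. Its integral over a parallel sphere of the upper end of $S^m$, with the boundary orientation, is $-8\pi m\langle e,e_4\rangle$. The lower end gives the opposite value. The two ends of $S^m_\xi$ thus contribute $-8\pi m\langle e,\xi\rangle$ in total.

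On a closed cross section of an end we may replace the undifferentiated $\nu$ in $\Omega_e$ by $\nu-\nu_\infty$, where $\nu_\infty$ is the limiting normal, because the difference is exact. Now $\nu-\nu_\infty=O(\rho^{-1/2})$ and $d\nu=O(\rho^{-3/2})$. Passing to the graph changes these by $O(\rho^{\gamma-1})$ and $O(\rho^{\gamma-2})$. The boundary integral changes by $O(\rho^{\gamma-1/2})$, which tends to zero.
\end{proof}

\subsection{Capped solutions and building blocks}

\begin{definition}
Let $M$ be a compact connected solution with nonempty boundary. A \emph{cap} for $M$ is a smooth compact immersed hypersurface $\CC$, possibly disconnected, such that $\partial\CC=\partial M$, the union $M\cup\CC$ is a closed $C^1$ hypersurface with continuous normal, and $\GG[\CC]>0$ up to the boundary. We call $M$ \emph{nondegenerate} if $\LL$ has trivial Dirichlet kernel on $M$.
\end{definition}

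Since the inequality on $\CC$ is strict, a cap can be adjusted to any sufficiently small smooth change of $\partial M$ and of the tangent planes along it.

\begin{lemma}\label{lem:shrink}
Let $M$ have a cap. Removing a sufficiently thin boundary collar gives a nondegenerate solution with a cap close to the original one.
\end{lemma}

\begin{proof}
The operator $\LL$ is symmetric by Lemma~\ref{lem:reduction}. Its Dirichlet eigenvalues depend continuously on the width of the collar, and they are strictly monotone by unique continuation. None of them vanishes when the width is small and positive.
\end{proof}

Fix a point $o\in X$ and let $f=\operatorname{dist}(o,\cdot)^2$. Choose $f_0>0$ so small that $X_0=\{f\leq f_0\}$ is compact and $f$ is smooth near $X_0$.

\begin{proposition}[Building blocks]\label{prop:blocks}
For every $\eta>0$ there is $\delta_0(\eta)>0$ such that the following holds for $0<\delta\leq\delta_0(\eta)$. The unit tangent bundle over $X_0$ is covered by the interiors of finitely many compact sets, each of which parametrizes a smooth family $N(x,\nu)$ of nondegenerate solutions with caps. Moreover,
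\begin{enumerate}
\item $N(x,\nu)$ has a marked interior point with position $x$ and normal $\nu$;
\item $\partial N(x,\nu)$ has distance at least $\delta$ from $x$ in $X$;
\item $f\leq f(x)+\eta\delta$ on $N(x,\nu)$ and on its cap.
\end{enumerate}
\end{proposition}

\begin{proof}
By compactness it suffices to work near one unit vector $(x_*,\nu_*)$. Choose a unit vector $e\ne\pm\nu_*$ in $T_{x_*}X$ such that $|df|\leq\eta/10$ on the unit vectors of $e^\perp$. In $T_{x_*}X$, take the part $\{\rho\leq2\}$ of a Schwarzschild hypersurface with axis $e$ and small parameter $m$. It has a point with normal $\nu_*$ at distance $O(m)$ from its center. Mark this point and translate it to the origin. Close each end tangentially by part of an ellipsoid of revolution with equatorial radius $3$ and axial semiaxis $O(\sqrt m)$. On these caps $H-|A|>0$. For small $m$, the linear function $df$ is at most $\eta/2$ on the whole model.

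The Gauss image of the Schwarzschild part is the complement of two small balls in $\Sph^3$. Its first Dirichlet eigenvalue is close to zero, and its second is strictly larger than $3$. By \eqref{eq:jacobi}, the model is nondegenerate.

Transplant the model by $y\mapsto\exp_x(\delta Oy)$, where $O:T_{x_*}X\to T_xX$ is an isometry. The rescaled equation $\delta\,\GG=0$ depends smoothly on $(\delta,x,O)$, and it is $H-|A|=0$ at $\delta=0$. The implicit function theorem gives nondegenerate solutions with the transplanted boundary, and the caps persist. Properties (2) and (3) hold for small $\delta$ and for $(x,O)$ near $(x_*,I)$. At $\delta=0$, the position and normal of the marked point are given by the submersion $(x,O)\mapsto(x,O\nu_*)$. For small $\delta$, this map therefore has a smooth section over a fixed neighborhood of $(x_*,\nu_*)$. This gives (1).
\end{proof}

\section{The Hessian equation with poles}\label{sec:poles}

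In this section we construct solutions of \eqref{eq:hessian} which behave like positive multiples of $\sqrt\rho$ near prescribed points. We use three known results.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item \textup{(Guan \cite{Guan})} Consider \eqref{eq:hessian} with smooth data and $\psi>0$ on a compact connected Riemannian three-manifold with nonempty smooth boundary. For every smooth subsolution $\underline v$ there is a smooth solution $v\geq\underline v$ with the same boundary values.
\item \textup{(Warren--Yuan \cite{WY})} For constant $\psi>0$, every continuous viscosity solution of $G(D^2v,\psi)=0$ in a domain of $\R^3$ is smooth.
\item \textup{(Savin \cite{Sav})} Let $F(D^2u,Du,u,x)$ be degenerate elliptic with $F(0,0,0,x)=0$. Suppose that $F$ is uniformly elliptic and $C^2$, with fixed bounds, in a fixed neighborhood of the zero jets. If a solution of $F=0$ in $B_1$ has sufficiently small supremum norm, then it has small $C^{2,1/2}$ norm in $B_{1/2}$.
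\end{enumerate}
\end{theorem}

\subsection{Compactness and a Liouville theorem}

\begin{lemma}\label{lem:compact}
On a domain in $\R^3$, suppose that metrics $g_j$ converge to the Euclidean metric, that $B_j\to D^2\phi$, and that $\psi_j\geq0$ converge to a constant $\psi_\infty$, all in $C^\infty_{\mathrm{loc}}$. Let $v_j$ be locally uniformly bounded smooth solutions of the corresponding equations \eqref{eq:hessian}. Then a subsequence converges locally uniformly to a viscosity solution $v$ of $G(D^2(\phi+v),\psi_\infty)=0$. The convergence is smooth if $\psi_\infty>0$. It is also smooth away from the origin if $\phi+v$ is a positive multiple of $\sqrt{|x|}$.
\end{lemma}

\begin{proof}
Center the barrier \eqref{eq:barrier} at a point $x_0$ and work in a ball of fixed radius. Choose $b$, then $\alpha$, and then $j$ large. Comparison in the punctured ball gives $v_j\leq v_j(x_0)+\alpha\sqrt\rho$. Since $x_0$ is arbitrary, the sequence is locally equicontinuous. Its limits are viscosity solutions.

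In both of the last two cases $v$ is smooth and $P$ is positive definite along it. In the first case this uses Theorem~\ref{thm:known}(2). On a small ball, the implicit function theorem gives exact solutions $z_j$ of the $j$th equation which converge smoothly to $v$. Apply Theorem~\ref{thm:known}(3) to $v_j-z_j$, and then the Schauder estimates.
\end{proof}

\begin{lemma}\label{lem:liouville}
Let $v$ be a continuous viscosity solution of $G(D^2v,0)=0$ in $\R^3\setminus\{0\}$ with $0\leq v\leq C\sqrt\rho$. Then $v$ is a multiple of $\sqrt\rho$.
\end{lemma}

\begin{proof}
Let $\mu_+(r)$ and $\mu_-(r)$ be the maximum and minimum of $v/\sqrt\rho$ on $\partial B_r$. Compare $v$ with the strict barriers $\mu_\pm(r)\sqrt\rho\pm\eps(r^2-\rho^2)$ and let $\eps\to0$. This gives
\begin{equation}\label{eq:squeeze}
 \mu_-(r)\leq v/\sqrt\rho\leq\mu_+(r)\qquad\text{in }B_r\setminus\{0\}.
\end{equation}
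Hence $\mu_\pm(r)$ are monotone and have limits $\mu_\pm$ as $r\to\infty$. The functions $r^{-1/2}v(rx)$ are equicontinuous by the preceding barrier argument. A limit $v_\infty$ satisfies $v_\infty\leq\mu_+\sqrt\rho$ and takes both values $\mu_\pm$ on the unit sphere. By concavity, $\LL_0v_\infty\geq0$ in the viscosity sense. The strong maximum principle gives $v_\infty=\mu_+\sqrt\rho$. Thus $\mu_+=\mu_-$, and \eqref{eq:squeeze} completes the proof.
\end{proof}

\subsection{A single pole}

\begin{proposition}\label{prop:single}
Let $B$ and $\psi>0$ be constant with $G(B,\psi)=0$. There is a unique $V\in C(\R^3)\cap C^\infty(\R^3\setminus\{0\})$ which solves \eqref{eq:hessian} away from the origin, equals $-1$ at the origin, and tends to zero at infinity. It satisfies
\begin{equation}\label{eq:Vdecay}
 |D^kV|\leq C_k|x|^{-4/5-k}\qquad(|x|\geq1).
\end{equation}
For some $\mu>0$,
\begin{equation}\label{eq:Vpole}
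 r^{-1/2}\bigl(V(rx)+1\bigr)\longrightarrow2\sqrt{\mu|x|}\quad\text{in }C^\infty_{\mathrm{loc}}(\R^3\setminus\{0\})\text{ as }r\to0.
\end{equation}
Both $V$ and $\mu$ depend continuously on $(B,\psi)$, and the estimates are locally uniform in these parameters.
\end{proposition}

\begin{proof}
Uniqueness follows from the maximum principle. Let $P$ be the derivative of $G$ at $(B,\psi)$, and set $|x|_*^2=\langle P^{-1}x,x\rangle$. Then
\begin{equation*}
 P^{ij}\partial_i\partial_j\bigl(-|x|_*^{-4/5}\bigr)=\tfrac4{25}|x|_*^{-14/5}.
\end{equation*}
For large $R_0$, the function $-(|x|_*/R_0)^{-4/5}$ is therefore a subsolution on $\{|x|_*\geq R_0/2\}$, since the quadratic error has relative size $O(R_0^{-2})$. Let $\underline V\leq0$ be a regularized maximum of this function and $-1$. By concavity and monotonicity, it is a smooth subsolution on $\R^3$. It equals $-1$ near the origin.

Apply Theorem~\ref{thm:known}(1) on the annuli $\{j^{-1}\leq|x|\leq j\}$. The solutions lie between $\underline V$ and $0$. By \eqref{eq:barrier}, they are at most $-1+C\sqrt\rho$ in the unit ball. Lemma~\ref{lem:compact} gives a limit $V$. The same bounds and uniqueness give continuity in the parameters. At a large radius $r$, the function $r^{-2}V(rx)$ is small. Theorem~\ref{thm:known}(3) and the Schauder estimates for the linear equation satisfied by $V$ then give \eqref{eq:Vdecay}.

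The strong maximum principle gives $V>-1$ away from the origin. By \eqref{eq:superadd}, $-1+c\sqrt\rho$ is a subsolution for every $c\geq0$. Hence $V+1\geq c\sqrt\rho$ in the unit ball for some $c>0$. By Lemmas~\ref{lem:compact} and~\ref{lem:liouville}, every sequence of rescalings in \eqref{eq:Vpole} has a subsequence converging smoothly to a positive multiple of $\sqrt\rho$. This remains true when the parameters vary in a compact set. Finally, if $|V+1-\alpha\sqrt\rho|\leq\eps\sqrt\rho$ on $\partial B_r$, with $\eps<\alpha$, then comparison gives
\begin{equation*}
 (\alpha-\eps)\sqrt\rho\leq V+1\leq(\alpha+\eps+br^{3/2})\sqrt\rho\qquad\text{in }B_r.
\end{equation*}
Thus the multiple is unique, and the convergence is locally uniform in the parameters. In particular, $\mu$ is continuous.
\end{proof}

\subsection{A net of poles}\label{subsec:net}

Let $M$ be a nondegenerate solution with cap $\CC$, obtained from Lemma~\ref{lem:shrink}. In particular, $M$ extends as a solution beyond its boundary. Let $\ell>0$ be small. Constants may depend on $M$ and $\CC$, but not on $\ell$.

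We first smooth $M\cup\CC$. In a collar $\partial M\times(-s_0,s_0)$ of the extended solution, it is the graph of a $C^{1,1}$ function $q$ which vanishes for $s\leq0$ and is smooth for $s\geq0$. Mollify $q$ in the variable $s$ with a kernel supported in $[-\ell,\ell]$, and return to $q$ near $s=s_0/2$ by a fixed cutoff. This gives a smooth closed hypersurface $\bar M$ with
\begin{equation}\label{eq:barM}
 |\nabla^kA|\leq C_k\ell^{-k}.
\end{equation}
Outside the layer $\{|s|\leq\ell\}$, it coincides with $M$ on one side and satisfies $\GG\geq c>0$ on the other. In the layer, $\GG\geq-C\ell$. Indeed, $\GG$ is concave in the second derivatives of $q$, while the one-jet of $q$ varies by $O(\ell)$ on the support of the kernel.

Regard $B$ and $\psi$ as fixed data on $\bar M$. Subtract from $\psi$ a large multiple of $\ell$ times a cutoff which equals one in the layer and is supported in $\{|s|\leq2\ell\}$. The result is a positive function $\psi_\ell$ with $G(B,\psi_\ell)\geq0$ everywhere.

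Let $\Lambda$ be a maximal $2\ell$-separated set among the points on the cap side which have distance at least $2\ell$ from $\{|s|\leq2\ell\}$. Write $d$ for the intrinsic distance from $\Lambda$. There is $C_1$ such that $\bar M=M$ and $\psi_\ell=\psi$ on $\{d\geq C_1\ell\}$. Since zero is a subsolution, Theorem~\ref{thm:known}(1) gives a smooth function $v\geq0$ with
\begin{equation}\label{eq:net}
 G(B+\nabla^2v,\psi_\ell)=0\quad\text{in }\{d>\ell^4\},\qquad v=0\quad\text{on }\{d=\ell^4\}.
\end{equation}

\begin{proposition}\label{prop:net}
For small $\ell$, the solution of \eqref{eq:net} satisfies
\begin{equation}\label{eq:vbounds}
 |\nabla^kv|\leq C_k\ell^2\min\{1,(d/\ell)^{1/2}\}\,d^{-k}\qquad\text{on }\{d\geq\ell^3\}.
\end{equation}
Suppose that $\ell\to0$, $p\in\Lambda$, $r\geq\ell^3$ and $r/\ell\to0$ along a sequence. Then a subsequence of $\ell^{-3/2}r^{-1/2}v(\exp_p(rx))$ converges in $C^\infty_{\mathrm{loc}}(\R^3\setminus\{0\})$ to $2\sqrt{m|x|}$, where $C^{-1}\leq m\leq C$.
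\end{proposition}

\begin{proof}
The curvature of $\bar M$ is uniformly bounded. Choose $b$ and then $\alpha$ large, and set $\beta(\rho)=\alpha\ell^{3/2}\sqrt\rho-b\rho^2$. For $0<\rho\leq3C_1\ell$, this is an increasing strict supersolution. We claim that
\begin{equation}\label{eq:upper}
 v\leq\beta(\min\{d,2C_1\ell\}).
\end{equation}
On $\{d\geq2C_1\ell\}$, constants are solutions, so $v$ attains its maximum on the boundary of that set. If \eqref{eq:upper} failed, the difference of its two sides would therefore have a positive maximum at a point with $\ell^4<d\leq2C_1\ell$. Let $\rho$ be the distance from a nearest pole. Then $v-\beta(\rho)$ would have a local maximum there, which is impossible.

On $B_\ell(p)$ with $p\in\Lambda$, we have $G(B,\psi_\ell)\geq c$. By \eqref{eq:superadd} and \eqref{eq:E}, the right-hand side of
\begin{equation}\label{eq:lower}
 v\geq c_0\bigl(\ell^{3/2}(\sqrt\rho-\ell^2)-\rho^2\bigr)\qquad(\ell^4\leq\rho\leq\ell)
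\end{equation}
is a subsolution for a small fixed $c_0>0$. It is negative on both boundary spheres, so \eqref{eq:lower} holds.

The rescaled function in the statement solves \eqref{eq:hessian} with data $(\lambda B,\lambda^2\psi_\ell)$, where $\lambda=(r/\ell)^{3/2}$. The second assertion now follows from \eqref{eq:upper}, \eqref{eq:lower} and Lemmas~\ref{lem:compact} and~\ref{lem:liouville}.

It suffices to check \eqref{eq:vbounds} along sequences of points with $\ell\to0$. The case $d/\ell\to0$ has just been treated. If $d$ is comparable to $\ell$, rescale lengths by $\ell^{-1}$ and $v$ by $\ell^{-2}$. By \eqref{eq:barM}, a subsequence of the tensors $B$ converges smoothly. The limit satisfies the Euclidean Codazzi equation and is therefore a Hessian. The functions $\psi_\ell$ converge to a positive constant, so Lemma~\ref{lem:compact} applies. If $d/\ell\to\infty$, then zero is a solution on the ball of radius $d/2$, and $0\leq v\leq C\ell^2=o(d^2)$. Theorem~\ref{thm:known}(3) and the linear Schauder estimates give \eqref{eq:vbounds}.
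\end{proof}

For $p\in\Lambda$, define $m_p$ by requiring that the mean of $v$ on $\partial B_{\ell^3}(p)$ be $2\sqrt{m_p}\,\ell^3$. Then $C^{-1}\leq m_p\leq C$ for small $\ell$. Uniformly in $p$,
\begin{equation}\label{eq:vpole}
 \ell^{-3}v(\exp_p(\ell^3x))-2\sqrt{m_p|x|}\longrightarrow0\quad\text{in }C^\infty_{\mathrm{loc}}(\R^3\setminus\{0\}).
\end{equation}

\section{The approximate solutions}\label{sec:approx}

Throughout Sections~\ref{sec:approx} and~\ref{sec:linear}, we keep the notation of Subsection~\ref{subsec:net} and assume that $M\cup\CC$ lies in the interior of $X_0$. We fix $\eta$, $\delta$ and the blocks of Proposition~\ref{prop:blocks}. The construction depends on parameters
\begin{equation*}
 \xi=(\xi_p)_{p\in\Lambda},\qquad \xi_p\in\R^4,\qquad|\xi_p|\leq\eps,
\end{equation*}
where $\eps$ is small. Constants are independent of $\ell$, $\eps$, $p$ and $\xi$. The notation $o(1)$ refers to $\ell\to0$ and is uniform in $p$ and $\xi$.

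\subsection{Inserting the necks}

For $p\in\Lambda$, identify $T_pX$ with $\R^4$ so that the normal of $\bar M$ is $e_4$. Choose one family of blocks defined on a neighborhood of fixed size of $(p,-e_4)$, and let $e=(e_4+\xi_p)/|e_4+\xi_p|$. Use normal coordinates $y$ at the marked points, chosen smoothly in the family. Let $V$ and $\mu$ be given by Proposition~\ref{prop:single} for the values of $(B,\psi)$ at the marked point of $N(p,-e)$. Put
\begin{equation*}
 \tau=\ell\left(\frac{m_p|e_4+\xi_p|}{\mu}\right)^{1/3},\qquad c(s)=\exp_p(se),\qquad N_p=N\bigl(c(\tau^2),-c'(\tau^2)\bigr).
\end{equation*}
Over $N_p$, take the graph of $\tau^2V(y/\tau)$, multiplied by a fixed cutoff which equals one near $y=0$ and vanishes near $\partial N_p$. Since $V(0)=-1$, this graph sends the marked point to $p$.

Consider both graphs in the ambient coordinates $\ell^{-3}\exp_p^{-1}$. By \eqref{eq:vpole}, the graph of $v$ over $\bar M$ approaches $\{x_4=-2\sqrt{m_p\rho}\}$ smoothly away from the origin. By \eqref{eq:Vpole}, the graph over $N_p$ approaches $T_{\xi_p}\{x_4=2\sqrt{m_p\rho}\}$. These models differ from the two ends of $S^{m_p}_{\xi_p}$ by $O(\rho^{-1/2})$.

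Choose $L=L(\ell)\leq\ell^{-1/10}$ tending to infinity so slowly that, for $L\leq\rho\leq2L$, the two graphs differ from these ends by functions whose $k$th derivatives are $O(L^{-1/2-k})$ for $k\leq6$. Use $S^{m_p}_{\xi_p}$ for $\rho\leq L$, use the graphs for $\rho\geq2L$, and interpolate by a cutoff. Doing this at every pole gives a compact connected immersed hypersurface $\Sigma_\xi$ with boundary $\bigcup_p\partial N_p$. For fixed $\ell$, we parametrize it on a fixed manifold, continuously in $\xi$.

\subsection{The error estimate}

Define the local length scale $r$ on $\Sigma_\xi$ as follows. It is $d$ on the graph over $\bar M$, it is the distance from the marked point on the graph over $N_p$, and it is $\ell^3\rho$ on the necks. These are comparable on the overlaps. Set
\begin{equation*}
 \kappa=1+(\ell/r)^{3/2},\qquad
 \omega=\begin{cases}\ell^{11/5}(\ell/r)^{2/5}&\text{on the blocks where }r\geq\ell,\\ \ell^3(r/\ell^3)^{2/5}&\text{elsewhere.}\end{cases}
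\end{equation*}
Then
\begin{equation}\label{eq:weights}
 \kappa r\leq C,\qquad\omega\leq C\kappa r^2.
\end{equation}
Let $\|w\|$ be the supremum over $x\in\Sigma_\xi$ of $\omega(x)^{-1}$ times the $C^{2,1/2}$ norm of $w$ on a ball of small fixed radius about $x$ in the metric $r(x)^{-2}g$. Define $\|F\|'$ in the same way, using the factor $r^2\omega^{-1}$ and the $C^{0,1/2}$ norm.

\begin{lemma}\label{lem:error}
For small $\eps$ and $\ell$, the hypersurface $\Sigma_\xi$ satisfies
\begin{equation}\label{eq:geometry}
 |\nabla^kA|\leq C\kappa r^{-k}\quad(k\leq3),\qquad\sqrt{|B|^2+\psi}\geq C^{-1}\kappa,\qquad P\geq C^{-1}I.
\end{equation}
Moreover, $\|\GG[\Sigma_\xi]\|'\leq C\eps+o(1)$.
\end{lemma}

\begin{proof}
The first bound follows from Propositions~\ref{prop:single} and~\ref{prop:net}. Where $r/\ell$ is small, the same propositions show that $|B|$ is comparable to $\kappa$ and that the eigenvalues of $B/|B|$ are close to $\frac13(-1,2,2)$. Elsewhere $B$ is bounded and $\psi$ has a positive lower bound. This proves \eqref{eq:geometry}.

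For a graph $u$ of bounded slope over a hypersurface with $|A|+|u||\nabla A|\leq C$, the quantities $\GG$ and $G(B+\nabla^2u,\psi)$ differ by at most
\begin{equation}\label{eq:freeze}
 C\bigl(|u|+|\nabla u|+(|u|+|\nabla u|^2)|\nabla^2u|\bigr).
\end{equation}
We estimate the error region by region. By \eqref{eq:geometry}, one derivative costs a factor $C/r$ in each estimate, so the H\"older bounds follow as well.

On either graph with $L\ell^3\leq r\leq\ell$, we have $|u|\leq C\ell^2$, $|\nabla u|\leq C\kappa r$ and $|\nabla^2u|\leq C\kappa$. On the blocks, replacing the data by constants causes a further error $O(r+\ell^2+\kappa r^2)$. Hence $|\GG|\leq C\kappa(r+\ell^3/r)$, and
\begin{equation*}
 r^2\omega^{-1}|\GG|\leq C(r+\ell^3/r)(r/\ell^3)^{1/10}\leq C(\ell^{4/5}+L^{-9/10}).
\end{equation*}
On the graph over $\bar M$ with $r\geq\ell$, equations \eqref{eq:vbounds} and \eqref{eq:freeze} give $|\GG|\leq C\ell^2/r$. This includes the error from $\psi-\psi_\ell$. On a block with $r\geq\ell$, zero solves both the exact equation and the constant coefficient equation. The error, including that of the cutoff, is therefore bounded by
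\begin{equation*}
 C\bigl(|V_\tau|+|DV_\tau|+r|D^2V_\tau|\bigr)\leq C\ell^2(\ell/r)^{4/5}r^{-1},\qquad V_\tau=\tau^2V(\cdot/\tau).
\end{equation*}
In both regions, $r^2\omega^{-1}|\GG|\leq C\ell^{1/5}r^{3/5}$.

On the interpolation annuli, $|\GG|\leq C\ell^{-3}L^{-5/2}+C$, whereas $\omega/r^2$ is comparable to $\ell^{-3}L^{-8/5}$. On the rest of a neck, the ambient metric and the lower order terms contribute $O(1)$. The deformation by $\xi_p$ contributes $O(\eps\ell^{-3})$, supported where $r$ is comparable to $\ell^3$. Together these estimates prove the lemma.
\end{proof}

\section{The linearized equation}\label{sec:linear}

The linearization of $\GG$ at $\Sigma_\xi$ has the form
\begin{equation*}
 \LL w=P^{ij}\nabla_i\nabla_jw+\langle W,\nabla w\rangle+Uw,\qquad|W|\leq C,\quad|U|\leq C\kappa^2,
\end{equation*}
with the corresponding H\"older bounds at scale $r$. Translations of the necks give an approximate kernel. Fix a nonnegative cutoff $\chi(x_4)$ supported in $(-1,1)$ with $\chi(0)=1$. For $t\in\R^4$, let $Z_p(t)$ be the function $\ell^{-3}\chi\langle t,\nu_0\rangle$ on the neck at $p$, extended by zero.

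\begin{proposition}[Uniform inverse]\label{prop:linear}
If $\eps$ and $\ell$ are sufficiently small, then for every $F\in C^{0,1/2}(\Sigma_\xi)$ there are unique $w$ and $(t_p)$ with
\begin{equation}\label{eq:linear}
 \LL w=F+\sum_pZ_p(t_p),\qquad w|_{\partial\Sigma_\xi}=0,\qquad\int_{S^{m_p}}\chi w\,\nu_0=0\quad(p\in\Lambda).
\end{equation}
They satisfy $\|w\|+\max_p|t_p|\leq C\|F\|'$.
\end{proposition}

\begin{proof}
The problem has Fredholm index zero, so it suffices to prove the estimate. Suppose that it fails along a sequence with $\eps,\ell\to0$. Normalize so that $\|w\|+\max|t_p|=1$ and $\|F\|'\to0$. We pass to subsequences without comment.

\textbf{Step 1. The necks.} Rescale by $\ell^{-3}$ at any sequence of necks. By \eqref{eq:jacobi}, the limit satisfies
\begin{equation*}
 (\Delta_{\Sph^3}+3)w=\frac{H}{|\det A|}\chi\langle t,\nu_0\rangle\qquad\text{on }\Sph^3\setminus\{\pm e_4\}.
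\end{equation*}
The bound $|w|\leq C\rho^{2/5}$ says that $w$ grows at most like the power $-4/5$ of the distance from the poles. The singularities are therefore removable. Testing with $\langle t,\nu_0\rangle$ gives $t=0$. Then $w$ is a linear function on $\Sph^3$, and the last condition in \eqref{eq:linear} gives $w=0$.

It follows that $\max|t_p|\to0$. By the Schauder estimates, there are points $x$ with $|w(x)|\geq c\,\omega(x)$. By what we have just proved, $r(x)/\ell^3\to\infty$. Rescale lengths by $r(x)^{-1}$ and $w$ by $\omega(x)^{-1}$. We obtain a nonzero solution $w$ of a limiting homogeneous equation. If $r(x)\to0$, this equation has no lower order terms, because $\kappa r\to0$.

\textbf{Step 2. The case $r(x)/\ell\to0$.} The limit solves $\LL_0w=0$ on $\R^3\setminus\{0\}$ with $|w|\leq C\rho^{2/5}$. Since $2/5$ is not an indicial root of \eqref{eq:cone}, expansion in spherical harmonics gives $w=0$.

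\textbf{Step 3. The remaining points on the blocks.} If $r(x)$ is comparable to $\ell$, the limit is defined on $\R^3\setminus\{0\}$ and tends to zero at the origin and at infinity. It vanishes by the maximum principle. If $\ell\ll r(x)\ll1$, it solves a constant coefficient equation on $\R^3\setminus\{0\}$ with $|w|\leq C\rho^{-2/5}$. The singularity is removable, and again $w=0$. If $r(x)$ is bounded below, we obtain an element of the Dirichlet kernel of a block, with a removable singularity at the marked point. It vanishes by nondegeneracy.

\textbf{Step 4. The remaining points over $\bar M$.} If $r(x)$ is bounded below, the limit solves $\LL w=0$ in $M$ with $|w|\leq C\operatorname{dist}(\cdot,\partial M)^{2/5}$. It vanishes by nondegeneracy. If $\ell\ll r(x)\ll1$, it solves a constant coefficient equation in a half-space $\{x_1>0\}$ with $|w|\leq Cx_1^{2/5}$. Comparison in slabs with arbitrarily small multiples of $x_1$ gives $w=0$.

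Finally, suppose that $r(x)$ is comparable to $\ell$. The rescaled poles converge to a separated set $\Lambda_\infty$ which is a net either in $\R^3$ or in a half-space $\{x_1\leq0\}$. The limit solves a uniformly elliptic equation $P^{ij}\partial_i\partial_jw=0$ on $\R^3\setminus\Lambda_\infty$, and $|w|\leq C\operatorname{dist}(\cdot,\Lambda_\infty)^{2/5}$. In the half-space case, the same comparison in slabs gives $\sup|w|=\sup_{\{x_1\leq1\}}|w|$. In both cases, therefore, $|w|$ has a finite positive supremum which is approached at points of bounded distance from $\Lambda_\infty$. These points stay away from $\Lambda_\infty$. Translate them to the origin and take a further limit. The new solution attains a nonzero extremum in the connected complement of a nonempty discrete set, and it tends to zero on that set. This contradicts the strong maximum principle.
\end{proof}

\section{Existence of an extension}\label{sec:exact}

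We can now prove the inductive step.

\begin{theorem}[Extension]\label{thm:extension}
Let $M$ be a solution with cap $\CC$ such that $M\cup\CC$ lies in the interior of $X_0$. Let $D$ be a compact subset of the interior of $M$, and let $0<\delta\leq\delta_0(\eta)$. There is a compact connected solution $M'$ with a cap $\CC'$ such that:
\begin{enumerate}
\item the interior of $M'$ contains a copy of a neighborhood of $D$, on which the two immersions are as close as desired in any $C^k$ norm;
\item $\max_{M'\cup\CC'}f\leq\max_{M\cup\CC}f+2\eta\delta$;
\item every path in $M'$ from $D$ to $\partial M'$ has length at least $\delta/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:shrink}, removing a collar so thin that it avoids $D$ and that the maximum of $f$ increases by less than $\eta\delta/2$. Form the hypersurfaces $\Sigma_\xi$.

\textbf{Step 1. Solution modulo the cokernel.} Write the value of $\GG$ on the graph of $w$ as $\GG[\Sigma_\xi]+\LL w+Q(w)$. At scale $r$, the pair $(rB,r\sqrt\psi)$ depends smoothly on the rescaled two-jet of $w/r$, with uniform bounds. The function $r\GG$ is homogeneous of degree one in this pair, whose norm is comparable to $\kappa r$ by \eqref{eq:geometry}. By \eqref{eq:weights}, the two-jet has size at most $C\kappa r\|w\|$. Taylor's formula gives $|Q(w)|\leq C\kappa^{-1}r^{-4}\omega^2\|w\|^2$ for small $\|w\|$. In the same way,
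\begin{equation*}
 \|Q(w)-Q(\tilde w)\|'\leq C(\|w\|+\|\tilde w\|)\|w-\tilde w\|.
\end{equation*}
Fix $\eps$ small, and then take $\ell$ small. Lemma~\ref{lem:error}, Proposition~\ref{prop:linear} and the contraction principle give a graph $w$ over $\Sigma_\xi$ on which
\begin{equation}\label{eq:modulo}
 \GG=\sum_pZ_p(t_p),\qquad\|w\|+\max_p|t_p|\leq C\eps.
\end{equation}
It is a smooth immersion by elliptic regularity, and the vectors $t_p$ depend continuously on $\xi$.

\textbf{Step 2. Balancing.} We claim that, for small $\ell$,
\begin{equation}\label{eq:inward}
 \langle t_p,\xi_p\rangle<0\qquad\text{whenever }|\xi_p|=\eps.
\end{equation}
Otherwise, rescale by $\ell^{-3}$ at a sequence of necks where this fails, with $\ell\to0$. A subsequence converges to a graph over some $S^m_{\zeta}$, where $|\zeta|=\eps$. It satisfies the growth condition of Lemma~\ref{lem:flux} with $\gamma=2/5$, and
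\begin{equation*}
 H-|A|=\chi\langle t,\nu_0\rangle,\qquad\langle t,\zeta\rangle\geq0.
\end{equation*}
The flux formula gives
\begin{equation*}
 \int(H+|A|)\chi\langle t,\nu_0\rangle\,\nu=-8\pi m\,\zeta.
\end{equation*}
In particular, $t\ne0$. On the support of $\chi$, the graph is $O(\eps)$-close in $C^2$ to $S^m$. If $\eps$ was chosen small enough, the inner product of the left-hand side with $t$ is therefore at least $c|t|^2$. This contradiction proves \eqref{eq:inward}.

Let $\Pi$ be the nearest point projection onto the closed ball of radius $\eps$ in $\R^4$. By Brouwer's theorem, the map $(\xi_p)\mapsto(\Pi(\xi_p+t_p))$ has a fixed point. There, either $t_p=0$, or $|\xi_p|=\eps$ and $t_p$ is a positive multiple of $\xi_p$. The latter is excluded by \eqref{eq:inward}. Hence the graph in \eqref{eq:modulo} is a solution $M'$.

\textbf{Step 3. The geometric conclusions.} Let $\ell\to0$. We have $\sup\omega\to0$, so $M'$ converges to $M$ near $D$. The convergence is smooth by elliptic regularity. Near its boundary, $M'$ is likewise smoothly close to the blocks $N_p$, so their caps can be adjusted to a cap $\CC'$. Every point of $M'\cup\CC'$ is within $o(1)$ of $M\cup\CC$, of a block, or of the cap of a block. The marked points are within $o(1)$ of $\CC$. Thus Proposition~\ref{prop:blocks}(3) gives (2). A path from $D$ to $\partial N_p$ must cross the neck at $p$. By Proposition~\ref{prop:blocks}(2), its length is at least $\delta-o(1)$. This proves (3).
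\end{proof}

\section{Completeness and proof of the main theorem}\label{sec:final}

Choose positive numbers $\eta_j$ and $\delta_j\leq\delta_0(\eta_j)$, for $j\geq0$, with
\begin{equation}\label{eq:sums}
 \sum_j\delta_j=\infty,\qquad\sum_j2\eta_j\delta_j<f_0.
\end{equation}
For example, divide the indices into consecutive finite groups numbered by $i\geq1$. On the $i$th group, take $\eta_j=2^{-i-2}f_0$ and choose sufficiently small $\delta_j$ with sum one.

Let $M_0$ be a block through $o$ with parameters $\eta_0,\delta_0$, and let $D_0$ be a closed ball in its interior. Suppose that $M_{j-1}$, its cap and $D_{j-1}$ have been constructed. Apply Theorem~\ref{thm:extension} with parameters $\eta_j,\delta_j$ to obtain $M_j$ and its cap. By \eqref{eq:sums}, they lie in the interior of $X_0$, so the induction continues. Let $D_j$ be the complement of a thin boundary collar in $M_j$. We choose it connected, with $D_{j-1}$ in its interior, and so that every path from $D_{j-1}$ to $\partial D_j$ has length at least $\delta_j/4$.

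By Theorem~\ref{thm:extension}(1), we may require that the immersions of $M_j$ and $M_{j-1}$ differ by at most $2^{-j}$ in $C^j(D_i)$ for every $i<j$. We may also require that lengths in $D_{j-1}$ change by a factor between $(1+2^{-j})^{-1}$ and $1+2^{-j}$. The immersions then converge smoothly on compact subsets of the connected manifold
\begin{equation*}
 \Sigma=\bigcup_jD_j
\end{equation*}
to an immersion into $X_0$ which solves \eqref{eq:main}. The manifold $\Sigma$ is noncompact and has no boundary.

A divergent path starting in $D_0$ contains, for every $j\geq1$, a subarc in $D_j$ from $\partial D_{j-1}$ to $\partial D_j$, and these subarcs can be chosen with disjoint interiors. Since $\prod_{j\geq1}(1+2^{-j})<3$, the $j$th subarc has length at least $\delta_j/12$ in the limit metric. By \eqref{eq:sums}, the path has infinite length. Hence $\Sigma$ is complete, and Lemma~\ref{lem:reduction}(1) gives Theorem~\ref{thm:main}.\qed

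\end{document}
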